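# Only finitely many hyperbolic rational homology spheres are spectrally large

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lin and Lipnowski conjectured that infinitely many hyperbolic rational homology three-spheres have spectral gap $\lambda_1^*>2$ on coexact 1-forms. We disprove this conjecture: there is $\varepsilon>0$ such that only finitely many have $\lambda_1^*\ge 2-\varepsilon$. The statement concerns a linear operator, but the proof uses the Seiberg–Witten equations.

## 1. Introduction

A *hyperbolic rational homology sphere* is a closed connected oriented three-manifold $Y$ of constant curvature $-1$ with $b_1(Y)=0$. Let $\lambda_1^*(Y)$ be the first eigenvalue of its Hodge Laplacian on coexact 1-forms.

Lin and Lipnowski [LL1], refining [L1], proved that if $\lambda_1^*(Y)>2$, then the Seiberg–Witten equations on $Y$ have no irreducible solutions, so $Y$ is an $L$-space. Such manifolds are called *spectrally large*. They found 23 examples by computer.

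**Previous results.** The best results known to me on infinite families are the following.

- Abdurrahman, Adve, Giri, Lowe and Zung [AAGLZ] constructed infinite families with a uniform positive lower bound on $\lambda_1^*$.
- Lin and Lipnowski [LL2] constructed a family whose gaps converge to a number in $[0.8196,0.8277]$, located by computer. They **conjectured that infinitely many hyperbolic rational homology spheres have $\lambda_1^*>2$** [LL2, Introduction].
- A lower bound on $\lambda_1^*$ was known to imply finiteness under extra hypotheses: a volume bound (by [LL1, Prop. 5.1]), or bounds on both $|H_1(Y;\mathbb Z)|$ and the rank of $\pi_1(Y)$ [AAGLZ, Cor. 1].

**New result.** We prove finiteness with no extra hypothesis.

> **Theorem.** There is $\varepsilon>0$ such that, up to isometry, only finitely many hyperbolic rational homology spheres satisfy $\lambda_1^*\ge 2-\varepsilon$. In particular, the conjecture of Lin and Lipnowski is false.

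Together with [LL2], this places the largest limit of $\lambda_1^*$ along sequences of distinct hyperbolic rational homology spheres in the interval $[0.8196,\,2)$.

As noted in [LL2], a conjecture of Ozsváth and Szabó predicts that $\lambda_1^*\le2$ for every hyperbolic integral homology sphere. The theorem confirms this prediction with at most finitely many exceptions.

The proof uses compactness and gives no numerical value for $\varepsilon$.

**Method.** We follow the key idea of Lin's paper [L2]. A large coexact gap reduces Seiberg–Witten theory to the Dirac operators of flat connections. A topological non-vanishing theorem for the nonlinear equations then constrains these linear operators.

We localize this idea to the region between two distant essential knots in $Y$. The double of their exterior has a taut foliation. It therefore carries a perturbed monopole whose current transports a prescribed small flux $t$ from one knot to the other.

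If $\lambda_1^*$ is at least almost $2$, this monopole is close to a flat connection on $Y$ away from the knots. The same hypothesis gives every flat Dirac operator on $Y$ a spectral gap. The spinor then decays exponentially away from the knots and cannot carry the flux.

Section 2 collects the basic estimates, Section 3 proves the main analytic inequality, and Section 4 produces the monopole. Section 5 proves the theorem.

## 2. Preliminaries

We identify vector fields with 1-forms, and write $\operatorname{curl}=*d$ and $\Delta=\operatorname{div}\nabla$. Unmarked norms $\|\cdot\|$ are $L^2$ norms.

### 2.1. Spinors

We describe a spin$^c$ structure on an oriented Riemannian three-manifold by a rank two Hermitian bundle with Hermitian endomorphisms $\sigma(v)$ satisfying
$$\sigma(v)\sigma(v')=\langle v,v'\rangle+i\sigma(v\times v').$$
Hermitian products are conjugate-linear in the first variable.

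A spin$^c$ connection $B$ has Dirac operator $D_B=i\sum_j\sigma(e_j)\nabla_{e_j}$. We write the curvature of its determinant line as $-2i*b$, and call $B$ *flat* if $b=0$. The field $b$ is divergence-free, and replacing $\nabla$ by $\nabla-ia$ adds $\operatorname{curl}a$ to $b$. With $s$ the scalar curvature, the Weitzenböck formula is
$$D_B^2=\nabla^*\nabla+\tfrac s4-\sigma(b).\tag{1}$$

For a spinor $\Psi$, put $u=|\Psi|^2$ and define its *current* $J=J(\Psi)$ by $\langle J,v\rangle=\langle\Psi,\sigma(v)\Psi\rangle$. Then $|J|=u$. Up to a constant rescaling of $\Psi$, the Seiberg–Witten equations perturbed by a divergence-free field $w$ are
$$D_B\Psi=0,\qquad b=w-J.\tag{SW$_w$}$$

We will also use the following identity, valid for any vector field $V$:
$$\operatorname{div}(\nabla_VV)=\operatorname{tr}\big((\nabla V)^2\big)+V(\operatorname{div}V)+\operatorname{Ric}(V,V).\tag{2}$$

The next lemma is a pointwise form of the computation in [L1, LL1], with an eigenvalue included.

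**Lemma 1.** Suppose $D_B\Psi=\mu\Psi$ on an open subset of a hyperbolic three-manifold, with $\mu$ a real constant. Then $\operatorname{div}J=0$, and
$$4u|\nabla\Psi|^2=|\nabla J|^2+|\operatorname{curl}J+2\mu J|^2,\tag{3}$$
$$\tfrac12\Delta u=|\nabla\Psi|^2-(\mu^2+\tfrac32)u-\langle b,J\rangle,\tag{4}$$
$$|\nabla J|^2=|\operatorname{curl}J|^2+2u^2+\operatorname{div}(\nabla_JJ),\tag{5}$$
$$|\operatorname{curl}J|^2+|\nabla u|^2-2u^2+2\mu\langle J,\operatorname{curl}J\rangle-2u\langle b,J\rangle=\operatorname{div}\big(u\nabla u-\tfrac12\nabla_JJ\big).\tag{6}$$

*Proof.* We have $\sum_j\sigma(e_j)\nabla_j\Psi=-i\mu\Psi$. Pairing with $\Psi$ and taking real parts gives $\operatorname{div}J=0$. Applying $\sigma(e_k)$, pairing with $\Psi$ and taking imaginary parts gives
$$\operatorname{curl}J+2\mu J=-2\operatorname{Im}\langle\Psi,\nabla\Psi\rangle.$$

At a given point, choose frames in which the $\sigma(e_j)$ are the Pauli matrices and $\Psi=(\sqrt u,0)$. If $\nabla_X\Psi=(p,q)$, then
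$$\nabla_XJ=2\sqrt u\,(\operatorname{Re}q,\operatorname{Im}q,\operatorname{Re}p),\qquad \operatorname{Im}\langle\Psi,\nabla_X\Psi\rangle=\sqrt u\operatorname{Im}p.$$
This proves (3).

Formula (4) follows from (1) with $s=-6$. Formula (5) follows from (2), from $\operatorname{Ric}=-2$, and from $|\nabla J|^2-\operatorname{tr}((\nabla J)^2)=|\operatorname{curl}J|^2$. To get (6), multiply (4) by $2u$ and substitute (3) and (5). ∎

**Lemma 2.** If $(B,\Psi)$ solves (SW$_w$) on a hyperbolic ball of radius $r\le 1$ and $|w|\le1$, then $u\le Cr^{-2}$ at the centre, with $C$ universal.

*Proof.* By (4), $\Delta u\ge2u^2-5u$. Take a standard cutoff $0\le\theta\le1$, compactly supported in the ball and equal to $1$ at the centre. At a positive maximum of $\theta^2u$ we have $\nabla u=-2u\nabla\theta/\theta$, and so
$$0\ge\Delta(\theta^2u)\ge u\big(2\theta^2u-5-8|\nabla\theta|^2-|\Delta\theta^2|\big).$$
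Hence $\theta^2u\le Cr^{-2}$. ∎

### 2.2. Consequences of a coexact gap

In this subsection, $Y$ is a hyperbolic rational homology sphere with $\lambda_1^*\ge1$.

The operator $\operatorname{curl}$ is self-adjoint on $L^2$ vector fields. Since $b_1=0$, its kernel consists of the gradients. The orthogonal complement of the kernel consists of the divergence-free fields, and there $\operatorname{curl}^2\ge\lambda_1^*$.

Let $P$ be the orthogonal projection onto the kernel. Let $G$ be the operator that vanishes on the kernel and inverts $\operatorname{curl}$ on its complement.

**Lemma 3.** If $\zeta$ is divergence-free and $f$ is a Lipschitz function with $|\nabla f|\le\kappa\le\frac14$, then
$$\|P(e^f\zeta)\|\le4\kappa\|e^f\zeta\|,\qquad\|e^fG\zeta\|\le4\|e^f\zeta\|.$$

*Proof.* This is the argument of Combes and Thomas [CT]. On the circle $|z|=\frac12$, the resolvent $\mathcal R(z)=(\operatorname{curl}-z)^{-1}$ has norm at most $2$. We have
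$$e^f\operatorname{curl}e^{-f}=\operatorname{curl}-\nabla f\times.$$
By a Neumann series, $e^f\mathcal R(z)e^{-f}$ has norm at most $4$ and differs from $\mathcal R(z)$ by at most $8\kappa$ in norm. Integrating over the circle,
$$P=-\frac1{2\pi i}\oint\mathcal R(z)\,dz,\qquad G=\frac1{2\pi i}\oint\mathcal R(z)\,\frac{dz}z.$$
Hence $\|e^fPe^{-f}-P\|\le4\kappa$ and $\|e^fGe^{-f}\|\le4$. Apply these bounds to $e^f\zeta$, using $P\zeta=0$. ∎

The next lemma is known; see [LL1, Prop. 5.1] and [AAGLZ, §2]. We include the short proof.

**Lemma 4.** There are universal constants $0<\iota<I$ such that the injectivity radius at every point of $Y$ lies in $[\iota,I]$.

*Proof.* By the Margulis lemma, a very short closed geodesic has an embedded tube of very large radius. The metric on the tube is $dx^2+\sinh^2x\,d\theta^2+\cosh^2x\,dz^2$. The form $h(x)\,dz$ is coclosed and has Rayleigh quotient
$$\int h'^2\tanh x\,dx\Big/\int h^2\tanh x\,dx.$$
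This is less than $1$ for a slowly varying cutoff $h$, which gives the lower bound.

For the upper bound, write the metric of $\mathbb H^3$ as $dz^2+e^{2z}(dx^2+dy^2)$. Consider the coclosed forms
$$\operatorname{curl}\big(h(z)\,\theta(x/N,y/N)\,dx\big),$$
with $h$ and $\theta$ nonzero, smooth and compactly supported. As $N\to\infty$, their Rayleigh quotients tend to $\int h''^2/\int h'^2$, which is less than $1$ for suitable $h$. So some compactly supported coclosed form on $\mathbb H^3$ has quotient less than $1$. A ball containing its support cannot embed isometrically in $Y$. ∎

## 3. A coercive estimate for currents

Integrating (6) gives the threshold $2$ of [LL1]. To get strictly below $2$, we first exclude the equality case. We use the standard description of unit spinors by an endomorphism of the tangent bundle, as in the theory of generalized Killing spinors.

**Lemma 5.** There is no spinor $\varphi$ on a ball in $\mathbb H^3$ such that, for the spin connection,
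$$D\varphi=0,\qquad|\varphi|=1,\qquad\operatorname{curl}^2J(\varphi)=2J(\varphi).$$

*Proof.* Suppose $\varphi$ is such a spinor, and put $V=J(\varphi)$. Since $|\varphi|=1$, there is a unique endomorphism $A$ of the tangent bundle with $\nabla_X\varphi=-\frac i2\sigma(AX)\varphi$. Then $\nabla_XV=AX\times V$, and
$$0=2D\varphi=\Big(\operatorname{tr}A+i\sigma\big(\textstyle\sum_je_j\times Ae_j\big)\Big)\varphi.$$
So $A$ is symmetric and traceless.

The $SU(2)$-connection $\nabla_X+\frac i2\sigma(AX)$ has a parallel unit spinor, so it is flat. The induced connection $\nabla_X-AX\times$ on the tangent bundle is therefore flat too. The curvature of $\mathbb H^3$ is $R(X,X')v=(X\times X')\times v$, so flatness reads
$$(\nabla_XA)X'-(\nabla_{X'}A)X=X\times X'+AX\times AX'.\tag{7}$$

For symmetric traceless $A$ we have $AX\times AX'=(A^2-\frac12|A|^2)(X\times X')$. Take $(X,X')=(e_i,e_j)$ in (7), pair with $e_k$, and sum over cyclic triples $(i,j,k)$. The left side vanishes because $A$ is symmetric, and we obtain $|A|^2=6$. Thus
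$$AX\times AX'=(A^2-3)(X\times X'),\qquad(\nabla_XA)X'-(\nabla_{X'}A)X=(A^2-2)(X\times X').\tag{8}$$

Next, $\operatorname{curl}V=\sum_je_j\times(Ae_j\times V)=AV$. Using (8),
$$d(AV)(X,X')=\langle(A^2-2)(X\times X'),V\rangle-2\langle AX\times AX',V\rangle=\langle(4-A^2)V,X\times X'\rangle.$$
So $\operatorname{curl}^2V=(4-A^2)V$, and the hypothesis gives $A^2V=2V$.

At each point, then, $A$ has an eigenvalue $\pm\sqrt2$, and its characteristic polynomial is $x^3-3x\pm\sqrt2$. The sign is constant by continuity. Hence $A$ has three distinct constant eigenvalues $\tau_1,\tau_2,\tau_3$.

Let $e_1,e_2,e_3$ now be an oriented orthonormal eigenframe. For $i\ne j$, take $(X,X')=(e_i,e_j)$ in the second equation of (8). Its $e_i$-component gives
$$(\tau_j-\tau_i)\langle\nabla_{e_i}e_j,e_i\rangle=0.$$
Therefore $\nabla_{e_i}e_i=0$ and $\operatorname{div}e_i=0$ for all $i$, and $\nabla_{e_i}e_j=c_i\,e_i\times e_j$ for some real functions $c_i$. Now (2) gives, for $\{i,j,k\}=\{1,2,3\}$,
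$$-2=\operatorname{Ric}(e_i,e_i)=-\operatorname{tr}\big((\nabla e_i)^2\big)=2c_jc_k.$$
Multiplying these three equations gives $(c_1c_2c_3)^2=-1$, which is impossible. ∎

**Proposition 6.** Given $r\in(0,1]$ and $C_0>0$, there is $\delta\in(0,1)$ with the following property.

Let $Y$ be a hyperbolic rational homology sphere with injectivity radius at least $3r$ and $\lambda_1^*\ge2-\delta$. Let $(B,\Psi)$ be a smooth spin$^c$ connection and spinor on an open set $O\subset Y$, satisfying
$$D_B\Psi=\mu\Psi,\qquad b=w-\nu J,\qquad|w|\le\delta,\qquad\nu u\le C_0,$$
where $\mu\in[-\delta,\delta]$ and $\nu\in\{0,1\}$ are constants. Let $\chi\ge0$ be a Lipschitz function on $Y$ such that the $2r$-neighbourhood of its support lies in $O$. Then
$$\delta\|\chi J\|\le\|P(\chi J)\|+\|u\nabla\chi\|.\tag{9}$$

*Proof.* Suppose there are counterexamples for a sequence $\delta\to0$. We suppress the index of the sequence. Put $\alpha=\chi J$, and rescale $\chi$ so that $\|\alpha\|=1$. Then $\|P\alpha\|<\delta$ and $\|u\nabla\chi\|<\delta$.

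*Step 1: global estimates.* Put $Q=\|\chi\operatorname{curl}J\|$ and $N=\|\chi\nabla J\|$. Multiply (5) and (6) by $\chi^2$, integrate by parts, and use $|\nabla u|\le|\nabla J|$. This gives
$$N^2\le Q^2+2+2\delta N,$$
$$Q^2+\|\chi\nabla u\|^2+2\nu\int\chi^2u^3\le2+2\delta+2\delta Q+3\delta N.$$
So $Q$ and $N$ are bounded, and the last right-hand side tends to $2$. On the other hand, the spectral gap gives
$$(Q+\delta)^2\ge\|\operatorname{curl}\alpha\|^2\ge(2-\delta)(1-\delta^2).$$
It follows that
$$\|\operatorname{curl}\alpha\|^2\to2,\qquad\|\chi\nabla u\|\to0,\qquad\nu\int\chi^2u^3\to0.\tag{10}$$

The spectral measure of $\alpha$ for $\operatorname{curl}^2$ is a probability measure on $[0,\infty)$. Its mean tends to $2$, and it gives mass less than $\delta^2$ to $[0,2-\delta)$. So it concentrates at $2$. Projecting $\alpha$ onto a slowly shrinking spectral interval around $2$, we obtain smooth fields $\beta$ with
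$$\|\alpha-\beta\|\to0,\qquad\|(\operatorname{curl}^2-2)\beta\|\to0.\tag{11}$$

Put $\varphi=\chi|\Psi|\Psi$. Then $|\varphi|=\chi u$ and $\alpha=J(\varphi)/|\varphi|$, the quotient being $0$ where $\varphi=0$. Moreover,
$$|D_B\varphi|\le\delta|\varphi|+u|\nabla\chi|+\tfrac12\chi|\nabla u|,\qquad|\nabla\varphi|\le u|\nabla\chi|+\tfrac12\chi|\nabla u|+\chi|\Psi||\nabla\Psi|.$$
By (3), $\|\nabla\varphi\|^2\le C_1$ for some constant $C_1>0$. By (10) and (11), the function
$$E=|D_B\varphi|^2+\big|\nabla|\varphi|\big|^2+|b||\varphi|^2+|\alpha-\beta|^2+|(\operatorname{curl}^2-2)\beta|^2$$
satisfies $\int_YE\le\epsilon$ for positive numbers $\epsilon\to0$.

*Step 2: localization to a ball.* We have
$$\int_Y\Big(\frac E\epsilon+\frac{|\nabla\varphi|^2}{C_1}\Big)\le2<3\int_Y|\varphi|^2.$$
All balls of radius $r$ in $Y$ have the same volume. Averaging over their centres, we find one such ball $U$ with
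$$\int_U\Big(\frac E\epsilon+\frac{|\nabla\varphi|^2}{C_1}\Big)<3\int_U|\varphi|^2.$$
This ball meets the support of $\chi$, so $\overline U\subset O$. Identify $U$ with a fixed ball in $\mathbb H^3$. Multiply $\varphi,\alpha,\beta$ by a common positive constant so that $\int_U|\varphi|^2=1$. Then $\int_UE\to0$ and $\int_U|\nabla\varphi|^2\le3C_1$.

*Step 3: passage to the limit.* By the Poincaré inequality, $|\varphi|$ converges in $L^2(U)$ to a constant $c>0$. Since $\int_U|b||\varphi|^2\to0$, the fields $b$ tend to zero in measure on $U$. They are bounded by $C_0+1$, so they tend to zero in $L^4(U)$.

In Coulomb gauge on $U$, the connections $B$ therefore converge to the spin connection in $W^{1,4}$, hence uniformly. In this gauge the spinors $\varphi$ are bounded in $W^{1,2}(U)$. A subsequence converges in $L^2(U)$ to a spinor $\varphi_\infty$ with $|\varphi_\infty|=c$ and $D\varphi_\infty=0$ weakly. By elliptic regularity, $\varphi_\infty$ is smooth.

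The map $\psi\mapsto J(\psi)/|\psi|$ is Lipschitz. So $\alpha$, and hence $\beta$, converges in $L^2(U)$ to $J(\varphi_\infty)/c$. Since $(\operatorname{curl}^2-2)\beta\to0$, we get $\operatorname{curl}^2J(\varphi_\infty)=2J(\varphi_\infty)$. The spinor $\varphi_\infty/c$ contradicts Lemma 5. ∎

**Corollary 7.** Let $Y$ and $\delta$ be as in Proposition 6. For every flat spin$^c$ connection $B_0$ on $Y$ and every $W^{1,2}$ spinor $\varphi$,
$$\|D_{B_0}\varphi\|\ge\delta\|\varphi\|.$$

*Proof.* Suppose $D_{B_0}\Psi=\mu\Psi$ with $|\mu|\le\delta$. Apply (9) with $O=Y$, $\chi=1$, $\nu=0$ and $w=0$. Since $\operatorname{div}J=0$, we have $PJ=0$. So $J=0$ and $\Psi=0$. ∎

## 4. Existence of monopoles

We use four published results.

**(a)** A closed oriented irreducible three-manifold containing a connected Thurston-norm-minimizing surface of genus at least two has a smooth cooriented taut foliation (Gabai [G, Thm. 5.5]).

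**(b)** A closed oriented three-manifold $Z\ne S^1\times S^2$ with such a foliation embeds as a separating hypersurface in a closed symplectic four-manifold $X$ such that $b^+(X)>1$ and $H^2(X;\mathbb Z)\to H^2(Z;\mathbb Z)$ is onto (Kronheimer–Mrowka [KM2, Prop. 15], building on work of Eliashberg–Thurston and Eliashberg).

**(c)** The canonical spin$^c$ structure of a closed symplectic four-manifold with $b^+>1$ has Seiberg–Witten invariant $\pm1$ (Taubes [T]).

**(d)** If $b^+(X)>1$, every Seiberg–Witten basic class vanishes on every embedded torus of self-intersection zero. This is a case of the adjunction inequality [KM1, MST].

The following consequence uses the neck-stretching argument of [KM1]. We give the proof because we need perturbations that are not exact.

**Proposition 8.** Let $Z$ be a closed connected oriented irreducible three-manifold whose Thurston norm is not identically zero. Then $Z$ has a spin$^c$ structure $\mathfrak s$ such that:

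1. $c_1(\mathfrak s)$ vanishes on every embedded torus;
2. for every metric and every smooth divergence-free field $w$, the equations (SW$_w$) have a smooth solution in $\mathfrak s$.

*Proof.* Take $X$ from (a) and (b), and let $\mathfrak s$ be the restriction of its canonical spin$^c$ structure. A torus in $Z$ has self-intersection zero in $X$, so (c) and (d) give the first assertion.

Let $X_N$ be $X$ with a metric that contains the product neck $[-N,N]\times Z$ and is independent of $N$ elsewhere. By the surjectivity in (b), there is a closed real 2-form $\Omega$ on $X_N$ that equals the pullback of $2*w$ on the neck and is independent of $N$ elsewhere.

For a spin$^c$ connection $\mathbb A$ on $X_N$, put $\widetilde F=F_{\mathbb A^t}+i\Omega$. We use the conventions of [KM3, §4], writing $\mathrm{cl}$ for Clifford multiplication. By (c), the equations
$$D^+_{\mathbb A}\Phi=0,\qquad\tfrac12\mathrm{cl}(\widetilde F^+)=(\Phi\Phi^*)_0$$
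have a solution for every $N$.

Expand the sum of the squared $L^2$ norms of these two equations by the Weitzenböck formula. This gives the energy identity
$$\int_{X_N}e=\frac14\int_{X_N}\widetilde F\wedge\widetilde F,\qquad e=\tfrac14|\widetilde F|^2+|\nabla\Phi|^2+\tfrac14|\Phi|^4+\tfrac s4|\Phi|^2-\tfrac12\langle\Phi,\mathrm{cl}(i\Omega^+)\Phi\rangle.$$
The form $\widetilde F$ is closed and its cohomology class is fixed, so $\int e$ is independent of $N$. Because of the quartic term, $e$ has a uniform pointwise lower bound. The complement of the neck has fixed volume, so the integral of $e$ over the neck is bounded above independently of $N$.

On a slice of the neck, let $(B,\Psi)$ be the restriction of $(\mathbb A,\Phi/\sqrt2)$. Discarding the components of $\widetilde F$ and $\nabla\Phi$ in the neck direction gives $e\ge e_Z$, where
$$e_Z=|b-w|^2+2|\nabla\Psi|^2+u^2+\tfrac s2u-2\langle w,J\rangle.$$
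By (1),
$$\int_Ze_Z=\|b-w+J\|^2+2\|D_B\Psi\|^2.$$
Letting $N\to\infty$, we find slices $(B_k,\Psi_k)$ on which this quantity tends to zero.

The formula for $e_Z$ then bounds $\|b_k\|_{L^2}$, $\|\Psi_k\|_{L^4}$ and $\|\nabla_{B_k}\Psi_k\|_{L^2}$. Put $B_k$ in Coulomb gauge, with harmonic part in a fixed fundamental domain. The pairs are then bounded in $W^{1,2}$. A subsequence converges weakly in $W^{1,2}$ and strongly in $L^4$. Its limit solves (SW$_w$) and is smooth by elliptic regularity. ∎

## 5. Proof of the theorem

Suppose the theorem is false. Then there are pairwise non-isometric hyperbolic rational homology spheres $Y_n$ with $\lambda_1^*(Y_n)\ge2-1/n$.

By Lemma 4, their injectivity radii lie in $[\iota,I]$ at every point. Their diameters $L_n$ tend to infinity, by Cheeger finiteness and Mostow rigidity.

We pass to subsequences and take $n$ large as needed, and we write $Y=Y_n$ and $L=L_n$. **All constants below are independent of $n$.**

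### Step 1. Two distant knots

Choose $p_1,p_2\in Y$ at distance $L$, and put
$$d(x)=\operatorname{dist}(x,\{p_1,p_2\}).$$
At each $p_i$ there is a geodesic loop of length at most $2I$. It represents a nontrivial conjugacy class $g_i$ in $\pi_1(Y)$.

Pass to a subsequence along which both pointed manifolds $(Y,p_i)$ converge smoothly, together with these loops. In each limit, perturb the loop to a smooth knot through the base point, and choose a tubular neighbourhood. Transplanting to $Y$ gives disjoint embeddings
$$j_i:S^1\times D(4)\to Y\qquad(i=1,2),$$
where $D(k)$ is the closed disc of radius $k$. The pulled-back metrics converge smoothly. The core $K_i$ of $j_i$ passes through $p_i$ and represents $g_i$.

Let $V(k)=\bigcup_ij_i(S^1\times D(k))$. There is a constant $R$ with $V(4)\subset\{d<R\}$. Put $M=Y\setminus\operatorname{int}V(1)$, and let $Z$ be the double of $M$.

**Claim.** $Z$ is irreducible, and its Thurston norm is not identically zero.

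A sphere in $M$ bounds a ball in $Y$. This ball contains neither $K_i$, because both knots are homotopically nontrivial. So $M$ is irreducible. Its boundary is incompressible, since an irreducible manifold with a compressible boundary torus is a solid torus. Hence $Z$ is irreducible.

For the Thurston norm we need two facts about the $g_i$.

- *If $g_1^m$ is conjugate to $g_1^{m'}$, then $m=m'$.* Translation lengths give $|m|=|m'|$. No nontrivial element is conjugate to its inverse, since a conjugating element would reverse its axis and so have a fixed point.
- *No nontrivial power of $g_1$ is conjugate to a power of $g_2$.* The class $g_i$ has translation length at least $2\iota$ and is represented by a loop at $p_i$ of length at most $2I$. So its closed geodesic lies within a bounded distance of $p_i$. For large $n$ the two closed geodesics are disjoint.

Let $T_1$ be the boundary torus of $M$ around $K_1$. The two facts show that, for every properly embedded oriented annulus in $M$, the part of its boundary on $T_1$ has total winding number zero along $K_1$.

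On the other hand, $K_1$ has finite order in $H_1(Y;\mathbb Z)$. So there is a class $z\in H_2(M,\partial M)$ whose boundary on $T_1$ has nonzero winding number along $K_1$.

Suppose the double of $z$ had Thurston norm zero in $Z$. It would then be represented by incompressible tori, which can be isotoped to meet $\partial M$ in essential circles. Their intersection with $M$ would represent $z$ by annuli and tori, which is impossible. This proves the claim.

### Step 2. A monopole carrying flux $t$

Let $\gamma$ be a minimizing geodesic from $p_1$ to $p_2$. There is a smooth vector field $\eta$ on $Y$, supported within distance $1$ of $\gamma$, with
$$|\eta|\le C,\qquad\operatorname{div}\eta=q_1-q_2.\tag{12}$$
Here $q_i$ is a bump function of integral $1$, supported in a small ball about $p_i$ inside $\operatorname{int}V(1)$.

To construct $\eta$, fix a small $r_0>0$ and divide $\gamma$ into segments of length between $r_0/2$ and $r_0$. Centre the same radial bump function, of radius $r_0$, at each division point. The difference of two consecutive bumps is the divergence of a uniformly bounded smooth field supported in an embedded ball of radius $3r_0$. Let $\eta$ be the sum of these fields. Their supports have bounded overlap because $\gamma$ is minimizing.

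The 2-form $*\eta$ is closed on $M$. Pull it back to $Z$ by a smooth folding map $Z\to M$ that is the identity on $Y\setminus V(2)$. Extend the hyperbolic metric of $M$ to any metric on $Z$.

Let $t>0$ be small enough that $|t\eta|\le1$; its value will be fixed in Step 5. Apply Proposition 8 with $w$ dual to $t$ times the pulled-back form. Restricting the solution gives a pair $(B,\Psi)$ satisfying
$$D_B\Psi=0,\qquad b=t\eta-J\qquad\text{on }Y\setminus V(2).\tag{13}$$
By Lemma 2, there is $C_0$, independent of $t$, such that
$$u\le C_0\quad\text{and}\quad|b|\le C_0+1\qquad\text{on }Y\setminus\operatorname{int}V(3).\tag{14}$$

### Step 3. Extending the connection over $Y$

Fix a spin structure on $Y$. On $M$, the connection $B$ is the spin connection twisted by a unitary connection on a line bundle $\mathcal L$, with $2c_1(\mathcal L)=c_1(\mathfrak s)|_M$. By Proposition 8(1), $\mathcal L$ is trivial on the two collars $V(4)\setminus\operatorname{int}V(3)$.

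On these collars the curvature is bounded by (14), and the metrics converge. Hence $\mathcal L$ has a trivialization there in which the connection form is uniformly bounded. Indeed, take Coulomb gauge for a fixed metric on the collar, reduce the harmonic part modulo the integral lattice, and use the $W^{1,4}$ estimate.

Multiply this connection form by a fixed cutoff that is $0$ near $\partial V(3)$ and $1$ near $\partial V(4)$. Then extend the bundle and the connection trivially over $V(3)$.

We obtain a smooth spin$^c$ connection $\widetilde B$ on all of $Y$, equal to $B$ outside $V(4)$. Its curvature field $\tilde b$ is divergence-free on $Y$ and satisfies $|\tilde b|\le C$, with $C$ independent of $t$.

### Step 4. The connection is close to a flat one away from the knots

Put $r=\min(1,\iota/3)$. Let $\delta=\delta(r,C_0)$ be given by Proposition 6, and put $\kappa=\delta/10$. Take $n$ large enough that $\lambda_1^*\ge2-\delta$, and require $|t\eta|\le\delta$. In this step the constants are also independent of $t$ and of the point $x$.

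Let $\rho$ be a Lipschitz cutoff with $\rho=0$ on $\{d\le R+3\}$, $\rho=1$ on $\{d\ge R+4\}$, and $|\nabla\rho|\le1$. For $x\in Y$, set
$$f=-\kappa\operatorname{dist}(x,\cdot),\qquad\chi=\rho e^f,\qquad\omega(x)=t+e^{-\kappa d(x)}.$$
By (13),
$$\chi J=-e^f\tilde b+\mathcal E,\qquad\text{where }\mathcal E=e^f\big((1-\rho)\tilde b+t\rho\eta\big).\tag{15}$$

We claim that $\|\mathcal E\|\le C\omega(x)$. The first term of $\mathcal E$ is supported in $\{d\le R+4\}$, which has bounded volume and on which $e^f\le Ce^{-\kappa d(x)}$. For the second term, parametrize $\gamma$ by arclength and let $\gamma(\ell_0)$ be a point closest to $x$. Since $\gamma$ is minimizing, $\operatorname{dist}(x,\gamma(\ell))\ge|\ell-\ell_0|/2$. Hence $\|e^f\eta\|\le C$, and the claim follows.

Similarly, (14) gives
$$\|u\nabla\chi\|\le\kappa\|\chi J\|+C\omega(x).$$
Lemma 3, applied to $\tilde b$, and (15) give
$$\|P(\chi J)\|\le4\kappa\|e^f\tilde b\|+\|\mathcal E\|\le4\kappa\|\chi J\|+C\omega(x).$$
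Now apply Proposition 6 with $O=\{d>R\}$, $\mu=0$, $\nu=1$ and $w=t\eta$. It yields
$$\delta\|\chi J\|\le5\kappa\|\chi J\|+C\omega(x).$$
Since $5\kappa=\delta/2$, we get $\|\chi J\|\le C\omega(x)$. By (15), $\|e^f\tilde b\|\le C\omega(x)$.

Put $a=G\tilde b$, so that $\operatorname{curl}a=\tilde b$ and $\operatorname{div}a=0$. Lemma 3 gives $\|e^fa\|\le C\omega(x)$. Let $U_x$ be the ball of radius $r$ about $x$. The interior elliptic estimate on the concentric embedded ball of radius $2r$ gives
$$\|a\|_{L^4(U_x)}\le C\|a\|_{W^{1,2}(U_x)}\le C\big(t+e^{-\kappa d(x)}\big)\qquad\text{for all }x\in Y.\tag{16}$$

The connection $B_0$ defined by $\nabla_{B_0}=\nabla_{\widetilde B}+ia$ is flat on all of $Y$, and
$$D_{\widetilde B}=D_{B_0}+\sigma(a).$$

### Step 5. The spinor decays exponentially

Let $R'\ge R+4$, and let $\varphi$ be a Lipschitz spinor on $Y$ supported in $\{d\ge R'\}$. On each ball $U_x$, apply the Hölder, Sobolev and Kato inequalities together with (16). Integrating over $x\in Y$ gives
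$$\|\sigma(a)\varphi\|^2\le C(t+e^{-\kappa R'})^2\big(\|\varphi\|^2+\|\nabla_{B_0}\varphi\|^2\big).$$
By (1), $\|\nabla_{B_0}\varphi\|^2=\|D_{B_0}\varphi\|^2+\frac32\|\varphi\|^2$. Using Corollary 7, we obtain
$$\|\sigma(a)\varphi\|\le C_2(t+e^{-\kappa R'})\|D_{B_0}\varphi\|,$$
where $C_2$ is independent of $n$, $t$ and $R'$.

Now **fix** $t>0$ and $R'$, independently of $n$, so that $|t\eta|\le\delta$ and $C_2(t+e^{-\kappa R'})\le\frac12$. Then every such $\varphi$ satisfies
$$\|D_B\varphi\|\ge\tfrac12\|D_{B_0}\varphi\|\ge\tfrac\delta2\|\varphi\|.\tag{17}$$

We apply Agmon's weighted argument. Let $\rho'$ be a Lipschitz cutoff with $\rho'=0$ on $\{d\le R'\}$, $\rho'=1$ on $\{d\ge R'+1\}$, and $|\nabla\rho'|\le1$. Take $\varphi=\rho'e^{\delta d/4}\Psi$. Since $D_B\Psi=0$ on the support of $\rho'$, the bound (14) gives
$$\|D_B\varphi\|\le\tfrac\delta4\|\varphi\|+C.$$
Together with (17), this bounds $\|\varphi\|$. Hence
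$$\int_{\{d\ge R'+1\}}e^{\delta d/2}\,u\le C.\tag{18}$$

### Step 6. The contradiction

Consider the shell
$$S=\{y\in Y:\ L/2-1\le\operatorname{dist}(p_1,y)\le L/2\}.$$
On $S$ we have $d\ge L/2-1$. So for large $n$, the shell lies in $\{d\ge R'+1\}$, and $J=t\eta-\tilde b$ there.

Let $h$ be the Lipschitz function of $\operatorname{dist}(p_1,\cdot)$ that equals $1$ up to distance $L/2-1$, equals $0$ from distance $L/2$ on, and is linear in between. Since $\tilde b$ is divergence-free on $Y$, (12) gives
$$\int_S\langle J,\nabla h\rangle=\int_Y\langle t\eta-\tilde b,\nabla h\rangle=-t\int_Yh\,(q_1-q_2)=-t.$$
Using $|J|=u$ and (18), we conclude that
$$t\le\int_Su\le C\,e^{-\delta(L-2)/4}.$$

The number $t>0$ is fixed, while $L=L_n\to\infty$. This contradiction proves the theorem. ∎
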